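\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\Pinf}{P^{(\infty)}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Dispersive decay and well-posedness in $L^1$]{Dispersive decay from $L^1$ data for the NLS and mKdV hierarchies, and the mKdV flow on finite measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the defocusing cubic nonlinear Schr\"odinger equation, the defocusing modified Korteweg--de Vries equation and all higher flows of their hierarchy obey the pointwise dispersive estimate of the linearized equation. The constant depends only on the scale-invariant $L^1$ norm of the initial datum, and no smallness, weight or derivative is involved. In the focusing case the estimate holds when this norm is below the sharp threshold $\pi/2$, and it holds up to a bounded term for data of any size. We deduce that the mKdV flows extend, globally in time and weak-$*$ continuously, to initial data that are finite measures. In the focusing case the singular part of the measure must have total variation less than $\pi/2$, so all $L^1$ data are covered for both signs. The proof splits the Riemann--Hilbert data into an analytic part and a remainder, separately for each point of the initial line.
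\end{abstract}

\maketitle

\section{Introduction and main results}

The nonlinear steepest descent method of Deift and Zhou \cite{DZ93} reduces the long-time analysis of an integrable equation to the deformation of contours in a Riemann--Hilbert (RH) problem. Before a contour can be moved, the reflection coefficient must be split into a function with an analytic continuation and a small remainder. This step uses smoothness of the reflection coefficient, that is, decay of the initial datum. The resulting estimates therefore depend on weighted norms of the datum.

The two basic examples are the cubic nonlinear Schr\"odinger (NLS) equation and the modified Korteweg--de Vries (mKdV) equation,
\begin{align}
iq_t+q_{xx}-2\sigma|q|^2q&=0,\label{nls}\\
q_t+q_{xxx}-6\sigma|q|^2q_x&=0,\label{mkdv}
\end{align}
with $q(x,0)=q_0(x)$, $x\in\R$. Here $\sigma=1$ is the defocusing case and $\sigma=-1$ the focusing case. With $p=2$ for \eqref{nls} and $p=3$ for \eqref{mkdv}, the linearized equations satisfy
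\begin{equation}\label{lin}
\|q(t)\|_{L^\infty}\le Ct^{-1/p}\|q_0\|_{L^1},\qquad t>0.
\end{equation}
The scaling $q\mapsto\lambda q(\lambda x,\lambda^pt)$ of the nonlinear equations preserves $\|q_0\|_{L^1}$. It is thus natural to ask whether \eqref{lin} survives, with $C$ depending only on this norm.

The rate $t^{-1/p}$ is known for small data in weighted Sobolev spaces \cite{HN,GPR,HG}. For large defocusing data in such spaces it is proved in \cite{DZ03,ChenLiu}. For the focusing NLS equation without eigenvalues or spectral singularities it holds when $\jb x^sq_0\in L^2$ with $s>1/2$ \cite{CP}; see also \cite{BJM}. All these spaces are strictly smaller than $L^1$, and their norms are not scale invariant. Data of finite mass are studied in \cite{XChen}, but no uniform rate is possible there because the mass is conserved. Estimates like \eqref{lin} hold for the mass-critical NLS equation \cite{FKVZ}, with a constant depending on the mass. That argument rests on scattering to free waves, which fails for \eqref{nls}. To our knowledge, \eqref{lin} has been open for \eqref{nls} and \eqref{mkdv} even when $\|q_0\|_{L^1}$ is small.

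A related problem is to solve \eqref{mkdv} when $q_0$ is an $L^1$ function or a finite measure. Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved well-posedness in $H^s$ for $s>-1/2$, which is sharp in that scale. These spaces contain neither $L^1$ nor the Dirac mass. Gr\"unrock and Vega \cite{GV} reached Fourier--Lebesgue spaces arbitrarily close to the critical one, which contains the finite measures, but not the critical space itself. At critical regularity the known results concern self-similar solutions \cite{PV,DK} and perturbations of small ones \cite{CCV,CC}. In the focusing case $2q$ is the curvature of a plane curve, so that an atom is a corner \cite{PV}. For \eqref{nls} the problem with a Dirac mass is ill posed \cite{KPV}.

In this paper we prove \eqref{lin} and construct the mKdV flow on measures. Our starting point is the work of Huang and Zhang \cite{HZ}, who extended the analysis of Charlier and Lenells \cite{CL} to the mKdV hierarchy. They pass to self-similar variables, replace the jump data by an analytic approximation, absorb this approximation into a parametrix, and recover the solution from the RH problem for the remainder. We follow this scheme. Their approximation comes from the Taylor expansion of the reflection coefficient at the stationary point, and no such expansion exists for $L^1$ data. Instead, we attach to each point $y$ of the initial line its own phase and its own analytic approximation, and we integrate in $y$. The $L^1$ norm then enters through the triangle inequality.

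\subsection{Main results}
For $p\ge2$, let the \emph{$p$-th flow} be the member of the Zakharov--Shabat hierarchy with dispersion relation $\omega(z)=2^{p-1}z^p$; see Section \ref{sec:lax}. The cases $p=2,3$ are \eqref{nls} and \eqref{mkdv}. For real data, $\sigma=1$ and $p=2n+1$, it is the $n$-th mKdV equation of \cite{HZ}, up to the reflection $x\mapsto(-1)^{n+1}x$. For a finite measure $\mu$ put
\begin{equation}\label{major}
\cN[\mu](x,t)=t^{-1/p}\int_\R\Big\langle\frac{x-y}{t^{1/p}}\Big\rangle^{-\kappa}d|\mu|(y),\qquad\kappa=\frac{p-2}{2p-2}.
\end{equation}
The kernel in \eqref{major} is the usual majorant of the linear fundamental solution. Note that $\kappa=0$ for NLS and $\kappa=1/4$ for mKdV.

\begin{theorem}\label{th1}
Let $p\ge2$ and $A>0$, and assume $A<\pi/2$ if $\sigma=-1$. There is a constant $C=C(p,A)$ such that every Schwartz solution of the $p$-th flow with $\|q_0\|_{L^1}\le A$ satisfies
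\begin{equation}\label{est1}
|q(x,t)|\le C\,\cN[q_0](x,t),\qquad x\in\R,\ t>0.
\end{equation}
In particular \eqref{lin} holds.
\end{theorem}

By density and well-posedness in $L^2$, the NLS estimate extends to $q_0\in L^1\cap L^2$. The threshold $\pi/2$ cannot be raised. Indeed, for $A>\pi/2$ the datum $(A/\pi)\operatorname{sech}x$ has $L^1$ norm $A$ and the eigenvalue $i(A/\pi-1/2)$ \cite{SY}, and an eigenvalue $z$ forces $\|q(t)\|_{L^\infty}\ge\im z$ for all $t$.

Beyond the threshold, solitons and spectral singularities cost only a bounded term. Call a set $\cK$ of finite measures \emph{admissible} in the following cases.
\begin{itemize}
\item $\sigma=1$, and $\cK$ is bounded in total variation.
\item $\sigma=-1$, and there are $A_1<\pi/2$ and $A_2<\infty$ such that every $\mu\in\cK$ can be written as $\mu_1+f\,dx$ with $|\mu_1|(\R)\le A_1$ and $\|f\|_{W^{1,1}}\le A_2$.
\end{itemize}
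For $\sigma=1$ every finite measure is admissible. For $\sigma=-1$ a measure is admissible exactly when its singular part has total variation less than $\pi/2$. For both signs, every compact subset of $L^1$ is admissible.

\begin{theorem}\label{th2}
Let $p\ge2$ and $\sigma=-1$, and let $\cK$ be admissible. There is $C=C(p,\cK)$ such that every Schwartz solution of the $p$-th flow with $q_0\in\cK$ satisfies
\begin{equation}\label{est2}
|q(x,t)|\le C\big(\cN[q_0](x,t)+1\big),\qquad x\in\R,\ t>0.
\end{equation}
\end{theorem}

The next theorem solves the Cauchy problem at critical regularity. Weak-$*$ convergence always refers to test functions in $C_0(\R)$.

\begin{theorem}\label{th3}
Let $p\ge3$ be odd and $\sigma=\pm1$. There is a unique map $\mu\mapsto q[\mu]$, from real admissible measures to $C(\R\times(0,\infty))$, with the following two properties.
\begin{enumerate}[label=\emph{(\alph*)}]
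\item If $\mu$ is a Schwartz function, then $q[\mu]$ is the classical solution of the $p$-th flow.
\item If $\mu_n\to\mu$ weak-$*$ within an admissible set, then $q[\mu_n]\to q[\mu]$ locally uniformly.
\end{enumerate}
The estimates \eqref{est1} and \eqref{est2} hold for $q[\mu]$ under the corresponding assumptions on $\mu$. For $p=3$, the function $q=q[\mu]$ lies in $L^3_{\rm loc}(\R\times[0,\infty))$, it solves \eqref{mkdv} in the sense of distributions, and $q(t)\to\mu$ as a distribution when $t\downarrow0$.
\end{theorem}

In particular, for both signs the mKdV solution map extends continuously to all real $L^1$ data. As in \cite{HKV}, uniqueness refers to the continuous extension. We do not claim uniqueness among all weak solutions, and we do not treat focusing data with a larger singular part.

Since rescalings of a measure converge to Dirac masses, Theorem \ref{th3} determines the self-similar limits at both ends of the time axis. Put $Q_c(X)=q[c\delta_0](X,1)$.

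\begin{corollary}\label{cor}
Let $q=q[\mu]$ be as in Theorem \ref{th3}.
\begin{enumerate}[label=\emph{(\alph*)}]
\item For each $x_0$, as $t\downarrow0$, $\;t^{1/p}q(x_0+t^{1/p}X,t)\to Q_{\mu(\{x_0\})}(X)$ locally uniformly in $X$.
\item If $\sigma=1$ or $|\mu|(\R)<\pi/2$, then $t^{1/p}q(t^{1/p}X,t)\to Q_{\mu(\R)}(X)$ uniformly in $X$ as $t\to\infty$.
\end{enumerate}
\end{corollary}

For $\sigma=1$, part (b) applied to Schwartz data identifies $Q_c$ with the rescaled Ablowitz--Segur solution of the Painlev\'e II hierarchy that appears in \cite{DZ93,HZ}. Thus every atom of the datum launches a Painlev\'e wave, whatever the rest of the datum is.

\subsection{Organization of the paper and notation}
Section \ref{sec:pre} recalls the direct scattering theory and bounds the Jost functions. Section \ref{sec:rh} analyses the RH problem uniformly in the datum, and Section \ref{sec:weak} treats weak-$*$ limits. The main results are proved in Section \ref{sec:proofs}. The appendix solves the scalar model problem on which the analytic approximation is based.

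Several ingredients come from earlier work. Treating oscillatory RH problems on the real line, without moving the contour, goes back to Varzugin \cite{Va} and Do \cite{Do}. The $L^2$ bound obtained from positivity of the jump is standard; see \cite{DZ03}. The use of an entire transfer matrix to bypass eigenvalues and spectral singularities comes from \cite{Zhou,BM}, and the $\bar\partial$ construction in the appendix follows \cite{MM}. The role of $\pi/2$ for eigenvalues is known from \cite{KS}.

We use the following notation.
\begin{itemize}
\item $z=\xi+i\eta$, $\jb x=(1+x^2)^{1/2}$ and $\sigma_3=\operatorname{diag}(1,-1)$. The vectors $e_1,e_2$ form the standard basis of $\C^2$, and $|\cdot|$ is the Euclidean norm of a vector or matrix.
\item $H^2$ is the Hardy space of the upper half-plane $\C_+$.
\item For a $2\times2$ matrix $X$ we put
\[
X^\#=\begin{pmatrix}\overline{X_{22}}&\sigma\overline{X_{21}}\\ \sigma\overline{X_{12}}&\overline{X_{11}}\end{pmatrix}.
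\]
This is a conjugate-linear, multiplicative and isometric involution. The group $\mathbb G=\{X=X^\#,\ \det X=1\}$ is $SU(1,1)$ for $\sigma=1$ and $SU(2)$ for $\sigma=-1$.
\item $\mu^{x,t}$ is the image of the measure $\mu$ under $y\mapsto(y-x)/t^{1/p}$.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Lax pair for the hierarchy}\label{sec:lax}
The facts in this subsection and the next are classical; see \cite{AKNS,FT,Zhou}. The $p$-th flow is the compatibility condition of
\begin{equation}\label{lax}
Y_x=\begin{pmatrix}-iz&q\\ \sigma\bar q&iz\end{pmatrix}Y,\qquad Y_t=V_pY.
\end{equation}
Here $V_p$ is a traceless polynomial in $z$ whose coefficients are differential polynomials in $q$ and $\bar q$. It reduces to $-i\omega(z)\sigma_3$ when $q=0$, and $V_p(\bar z)^\#=V_p(z)$. Schwartz data give global Schwartz solutions, which are real if $p$ is odd and $q_0$ is real. By translation and scaling invariance,
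\begin{equation}\label{scale}
q(x,t)=t^{-1/p}\,\cU(q_0^{x,t}),\qquad\text{where }\ \cU(q_0):=q(0,1).
\end{equation}
The transfer matrix $T(z)$ of \eqref{lax} between two points of the $(x,t)$-plane is entire in $z$, with $\det T=1$ and $T(\bar z)^\#=T(z)$.

\subsection{RH problem for the hierarchy}
Let $q$ be a Schwartz solution. For $\im z\ge0$, the Jost functions $u$ and $v$ are defined by
\begin{equation}\label{jost}
u_x=\begin{pmatrix}-2iz&q\\ \sigma\bar q&0\end{pmatrix}u,\quad u|_{x=+\infty}=e_2;\qquad
v_x=\begin{pmatrix}0&q\\ \sigma\bar q&2iz\end{pmatrix}v,\quad v|_{x=-\infty}=e_1.
\end{equation}
They are analytic in $\C_+$ and continuous up to $\R$. For each fixed solution and time, $u-e_2$ and $v-e_1$ are $O(\jb z^{-1})$ uniformly in $x$. The Weyl function $m=u_1/u_2$ satisfies
\begin{equation}\label{recover}
q(x,t)=\lim_{z\to i\infty}2iz\,m(x,t,z).
\end{equation}
With $\theta=xz+t\omega(z)$, both $ve^{-i\theta}$ and $ue^{i\theta}$ solve \eqref{lax}. Hence $a(z)=v_1u_2-v_2u_1$ is independent of $(x,t)$, and it equals the limit of $u_2$ as $x\to-\infty$.

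Where $a\ne0$, define the matrix $M=(v/a,\,u)$, which has determinant one. For real $\xi$ with $a(\xi)\neq0$,
\begin{equation}\label{NL}
M=N\,L(re^{2i\theta}),\qquad N=\begin{pmatrix}\bar u_2&u_1\\ \sigma\bar u_1&u_2\end{pmatrix}\in\mathbb G,\qquad L(\varrho)=\begin{pmatrix}1&0\\ \varrho&1\end{pmatrix}.
\end{equation}
The reflection coefficient $r(\xi)$ is independent of $(x,t)$, and $1-\sigma|r|^2=|a|^{-2}$. If $M$ is extended to the lower half-plane by $M(z)=M(\bar z)^\#$, then \eqref{NL} becomes the jump condition
\begin{equation}\label{jump}
M_+=M_-V,\qquad V=(L^\#)^{-1}L=\begin{pmatrix}1-\sigma|r|^2&-\sigma\bar re^{-2i\theta}\\ re^{2i\theta}&1\end{pmatrix}.
\end{equation}
If $p$ is odd and $q$ is real, then $N$ is real at $\xi=0$. Since $Ne^{-i\theta\sigma_3}$ solves \eqref{lax}, every transfer matrix is then real at $z=0$.

\subsection{Bounds on the Jost functions}

\begin{lemma}\label{lem:jost}
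The following bounds hold for all $x$ and $\im z\ge0$, at any fixed time.
\begin{enumerate}[label=\emph{(\alph*)}]
\item If $\sigma=1$, then $|u|,|v|\le e^{\|q\|_{L^1}}$ and $|u_2|\ge1$.
\item If $\sigma=-1$, then $|u|,|v|\le1$.
\item Let $\sigma=-1$ and $q=g+f$, with $\|g\|_{L^1}\le A_1<\pi/2$ and $\|f\|_{W^{1,1}}\le A_2$. Then $|u_2|\ge\frac12\cos A_1$ for $|z|\ge\rho$, where $\rho$ depends only on $A_1,A_2$. If $f=0$, we may take $\rho=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{jost},
\[
\partial_x|u|^2=4\eta|u_1|^2+2(1+\sigma)\re(qu_2\bar u_1),\qquad \partial_x\big(|u_2|^2-\sigma|u_1|^2\big)=-4\sigma\eta|u_1|^2.
\]
Integrating from $+\infty$ gives the bounds on $u$ in (a) and (b). The bounds on $v$ follow in the same way, integrating from $-\infty$.

For (c), suppose first that $f=0$. We have $m_x=-2izm+q+\bar qm^2$ and $(\log u_2)_x=-\bar qm$. The first equation gives $\arctan|m(x)|\le\int_x^\infty|q|$. The second then gives $|u_2(x)|\ge\cos\int_x^\infty|q|\ge\cos A_1$.

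In general, write the coefficient matrix of $u$ as $\Lambda+Q_g+Q_f$, where $\Lambda=\operatorname{diag}(-2iz,0)$ and $Q_g,Q_f$ are off-diagonal. Put
\[
S=\frac1{2iz}\begin{pmatrix}0&f\\ \bar f&0\end{pmatrix},\qquad\text{so that }\ [\Lambda,S]=-Q_f.
\]
For large $|z|$, the vector $w=(I+S)^{-1}u$ solves
\[
w_x=(\Lambda+Q_g+E)w,\qquad E=(I+S)^{-1}\big([Q_g,S]+Q_fS-S_x\big),
\]
and $\|E\|_{L^1}\le C/|z|$ with $C=C(A_1,A_2)$. The backward propagator of $\Lambda+Q_g$ is a contraction, by the computation for (b). So $w$, and therefore $u$, differs from the Jost function of $g$ by $O(1/|z|)$. This proves (c).
\end{proof}

\section{Uniform analysis of the RH problem for $M$}\label{sec:rh}

By \eqref{scale} it suffices to work at $(x,t)=(0,1)$, where $\theta=\omega(z)$. In this section $M$ and $m$ are evaluated at that point, while $u(y,z)$, $v(y,z)$ and $M^0(y,z)$ refer to the point $(y,0)$. We assume that
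\begin{equation}\label{H}
\|q_0\|_{L^1}\le A,\qquad |u_2(y,z)|\ge c\quad\text{for all }y\in\R,\ z\in\overline\Omega,
\end{equation}
where
\[
\Omega=\{z\in\C_+:|z|>\rho\},\qquad \Gamma=\{\xi\in\R:|\xi|>\rho\},
\]
and where $\rho=0$ if $\sigma=1$. Then $|a|\ge c$ on $\overline\Omega$. The symbol $\lesssim$ hides constants that depend only on $p$, $A$ and $c$, and we put $\cN=\cN[q_0](0,1)$. By Lemma \ref{lem:jost}, $|M^0|\lesssim1$ on $\R\times\overline\Omega$. Also $|r|\lesssim1$ on $\Gamma$.

\subsection{An approximate solution on the real line}
Put
\[
\varphi_y(z)=\omega(z)-yz.
\]
A real point $\xi$ is stationary for $\varphi_y$ when $y=\omega'(\xi)$. Near $\xi$, the RH problem at time one therefore resembles the problem at time zero and position $\omega'(\xi)$. This suggests the following definitions for $\xi\in\Gamma$:
\begin{equation}\label{betagamma}
\beta(\xi)=e^{2i\varphi_y(\xi)}\frac{v_2(y,\xi)}{a(\xi)u_2(y,\xi)}\bigg|_{y=\omega'(\xi)},\qquad
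\gamma(\xi)=e^{-2i\varphi_y(\xi)}u_1(y,\xi)u_2(y,\xi)\Big|_{y=\omega'(\xi)}.
\end{equation}
We also introduce the outer function
\[
\Delta(z)=\exp\bigg(\frac1{\pi i}\int_\Gamma\frac{\log|u_2(\omega'(s),s)|}{s-z}\,ds\bigg),\qquad z\in\C_+.
\]
Since $\log|\Delta|$ is the Poisson integral of a bounded function, $|\Delta|^{\pm1}\lesssim1$. Moreover $|\Delta(\xi)|=|u_2(\omega'(\xi),\xi)|$ almost everywhere on $\Gamma$. We will need no information on the argument of $\Delta$, which may be large. Define
\begin{equation}\label{P}
P=\Delta^{-\sigma_3}\begin{pmatrix}1+\beta\gamma&\gamma\\ \beta&1\end{pmatrix}\qquad\text{on }\Gamma.
\end{equation}

\begin{lemma}\label{lem:P}
We have $\det P=1$ and $|P|\lesssim1$. Almost everywhere on $\Gamma$,
\[
P=N^0L(re^{2i\omega})\quad\text{with }N^0\in\mathbb G.
\]
\end{lemma}

\begin{proof}
The first two claims are clear. Let $y=\omega'(\xi)$. Since $a+u_1v_2=u_2v_1$, the definitions \eqref{betagamma} give
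\[
e^{-i\varphi_y\sigma_3}M^0(y,\xi)e^{i\varphi_y\sigma_3}=u_2^{-\sigma_3}\begin{pmatrix}1+\beta\gamma&\gamma\\ \beta&1\end{pmatrix}.
\]
By \eqref{NL} at the point $(y,0)$, the left-hand side is an element of $\mathbb G$ times $L(re^{2iy\xi+2i\varphi_y})=L(re^{2i\omega})$. To obtain $P$ we multiply on the left by $(u_2/\Delta)^{\sigma_3}$. This matrix lies in $\mathbb G$ because $|u_2/\Delta|=1$.
\end{proof}

Thus $P$ satisfies the jump condition exactly, but it is not analytic.

\subsection{Analytic approximation}

\begin{lemma}\label{lem:split}
There are decompositions $\beta=\beta_a+\beta_r$ and $\gamma=\gamma_a+\gamma_r$ on $\Gamma$ with the following properties.
\begin{enumerate}[label=\emph{(\alph*)}]
\item $\beta_a$ and $\gamma_a$ extend analytically to $\Omega$, where $|\beta_a|+|\gamma_a|\lesssim1$.
\item $|\gamma_a(i\tau)|\lesssim\tau^{-2}$ for $\tau>\max(2,\rho)$.
\item The function $\varepsilon=|\beta_r|+|\gamma_r|$ satisfies $\|\varepsilon\|_{L^\infty(\Gamma)}\lesssim1$ and $\|\varepsilon\|_{L^1(\Gamma)}\lesssim\cN$.
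\item If $p\ge3$, then $\|\jb\xi^{1/2}\varepsilon\|_{L^1(\Gamma)}\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
From \eqref{jost},
\[
\partial_y\Big(\frac{e^{-2iyz}v_2}{au_2}\Big)=\frac{\sigma\bar q_0}{u_2^2}\,e^{-2iyz},\qquad
\partial_y\big(e^{2iyz}u_1u_2\big)=(q_0u_2^2+\sigma\bar q_0u_1^2)\,e^{2iyz}.
\]
For $z=\xi\in\Gamma$, the first bracket vanishes at $y=-\infty$ and the second at $y=+\infty$. Integrate up to $y=\omega'(\xi)$, and note that $\varphi_y'(\xi)=\omega'(\xi)-y$. We obtain
\begin{equation}\label{key}
\beta(\xi)=\int_\R g^+(y,\xi)E^+_y(\xi)\,dy,\qquad\gamma(\xi)=\int_\R g^-(y,\xi)E_y^-(\xi)\,dy,
\end{equation}
where
\[
g^+=\frac{\sigma\bar q_0}{u_2^2},\qquad g^-=-(q_0u_2^2+\sigma\bar q_0u_1^2),\qquad E_y^\pm=e^{\pm2i\varphi_y}\mathbf 1_{\{\pm\varphi_y'>0\}}.
\]
The functions $g^\pm(y,\cdot)$ are analytic in $\Omega$, and $|g^\pm(y,z)|\lesssim|q_0(y)|$ on $\overline\Omega$.

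The functions $E_y^\pm$ do not depend on the datum. Lemma \ref{lem:model} splits them as $H_y^\pm+h_y^\pm$, with $H_y^\pm$ bounded and analytic in $\C_+$. We define $\beta_a,\gamma_a$ by replacing $E_y^\pm$ with $H_y^\pm$ in \eqref{key}, and $\beta_r,\gamma_r$ by replacing $E_y^\pm$ with $h_y^\pm$. All four claims follow by integrating the bounds of Lemma \ref{lem:model} against $|q_0(y)|\,dy$.
\end{proof}

\subsection{Global parametrix}
We set
\begin{equation}\label{Pinf}
\Pinf=\Delta^{-\sigma_3}\begin{pmatrix}1+\beta_a\gamma_a&\gamma_a\\ \beta_a&1\end{pmatrix}\qquad\text{in }\Omega.
\end{equation}
This function is analytic, $\det\Pinf=1$, and
\begin{equation}\label{Pbounds}
|\Pinf|\lesssim1\ \text{ in }\Omega,\qquad|\Pinf-P|\lesssim\varepsilon\ \text{ on }\Gamma.
\end{equation}

We also note that $\Pinf-I\in L^2(\Gamma)$, with no claim of uniformity. Indeed, for each Schwartz datum the functions $\beta$, $\gamma$ and $\log|u_2(\omega'(\xi),\xi)|$ are $O(\jb\xi^{-1})$. Hence $\log\Delta\in L^2$, and $\Delta^{\pm1}-1\in L^2$ because $\re\log\Delta$ is bounded. Finally $\varepsilon\in L^1\cap L^\infty\subset L^2$.

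\subsection{Final transformation}
Define
\[
R(z)=M(z)\Pinf(z)^{-1}\quad\text{for }z\in\Omega,\qquad R(z)=R(\bar z)^\#\quad\text{for }\bar z\in\Omega.
\]
For each datum, $R$ is bounded and analytic, and its boundary values satisfy $R_\pm-I\in L^2(\Gamma)$. Put $W=\Pinf P^{-1}-I$, so that $|W|\lesssim\varepsilon$. By \eqref{NL} and Lemma \ref{lem:P},
\[
R_+(I+W)=MP^{-1}=N(N^0)^{-1}\in\mathbb G.
\]
This matrix is invariant under $\#$. Hence the additive jump of $R$ across $\Gamma$ is
\begin{equation}\label{J}
J:=R_+-R_-=R_-W^\#-R_+W.
\end{equation}
The matrix $W$ need not be small, so we cannot use a small norm argument. The next lemma replaces it.

\begin{lemma}\label{lem:R}
If $\sigma=-1$, then $|R|\lesssim1$ in $\Omega$. If $\sigma=1$, then $R-I\in H^2$ and $\|R_\pm-I\|_{L^2(\R)}\lesssim\|\varepsilon\|_{L^2}\lesssim\cN^{1/2}$.
\end{lemma}

\begin{proof}
For $\sigma=-1$, Lemma \ref{lem:jost}(b) applies at time one, so $|M|\lesssim1$ in $\Omega$. The claim follows from \eqref{Pbounds}.

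Let $\sigma=1$, so that $\Omega=\C_+$. The function $Z_+=M-\Pinf$ is bounded and analytic with boundary values in $L^2$. It therefore belongs to $H^2$. Put $Z_-=Z_+^\#$ on $\R$. With $L=L(re^{2i\omega})$ we have
\[
Z_+L^{-1}=(N-N^0)-(\Pinf-P)L^{-1},
\]
and the first bracket is invariant under $\#$. Subtracting from this identity its image under $\#$, and multiplying by $L$, we get
\[
Z_+=Z_-V+G,\qquad|G|\lesssim\varepsilon,
\]
with $V$ as in \eqref{jump}. The entries of the adjoint matrix $Z_-^*$ are entries of $Z_+$. Thus $\int_\R Z_+Z_-^*\,d\xi=0$, and
\[
\re\tr\int_\R Z_-VZ_-^*\,d\xi=-\re\tr\int_\R GZ_-^*\,d\xi.
\]
For $\sigma=1$ we have $\frac12(V+V^*)=\operatorname{diag}(|a|^{-2},1)\ge e^{-2A}I$. It follows that $\|Z_\pm\|_{L^2}\lesssim\|\varepsilon\|_{L^2}$. Now use $R-I=Z_+(\Pinf)^{-1}$ and $\|\varepsilon\|_{L^2}^2\le\|\varepsilon\|_{L^\infty}\|\varepsilon\|_{L^1}$.
\end{proof}

\begin{proposition}\label{prop:main}
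Under \eqref{H} we have
\begin{gather}
|q(0,1)|\lesssim\cN+\rho,\label{main}\\
|M(z)|\lesssim1+(\im z)^{-1/2},\qquad z\in\Omega.\label{Mbound}
\end{gather}
If $p\ge3$, there are $C$ and $\tau_0$, depending only on $p,A,c,\rho$, such that
\begin{equation}\label{unif}
\big|2iz\,m(z)-q(0,1)\big|\le C\tau^{-1/4},\qquad z=i\tau,\ \tau\ge\tau_0.
\end{equation}
\end{proposition}

\begin{proof}
The bound \eqref{Mbound} follows from $M=R\Pinf$, Lemma \ref{lem:R} and the pointwise estimate for $H^2$ functions. By \eqref{J} and Lemma \ref{lem:R}, for both signs,
\[
\|J\|_{L^1(\Gamma)}\lesssim\|\varepsilon\|_{L^1}+\|\varepsilon\|_{L^2}^2\lesssim\cN.
\]
Since $R$ is bounded and $R_\pm-I\in L^2(\Gamma)$, Cauchy's formula gives, for $z\in\Omega$,
\[
R(z)-I=\frac1{2\pi i}\int_\Gamma\frac{J(s)}{s-z}\,ds-\frac1{2\pi i}\oint_{|\zeta|=\rho}\frac{R(\zeta)-I}{\zeta-z}\,d\zeta.
\]
The circle is oriented counterclockwise. It is absent if $\rho=0$, and otherwise $\sigma=-1$ and $|R|\lesssim1$ on it. Put
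\[
R_1=-\frac1{2\pi i}\int_\Gamma J\,ds+\frac1{2\pi i}\oint_{|\zeta|=\rho}(R-I)\,d\zeta,\qquad\text{so that }\ |R_1|\lesssim\cN+\rho.
\]
For $z=i\tau$ with $\tau>2\rho$ we then have
\begin{equation}\label{Rexp}
|z(R(z)-I)-R_1|\lesssim\int_\Gamma\min\Big(1,\frac{|s|}\tau\Big)|J(s)|\,ds+\frac{\rho^2}\tau,
\end{equation}
which tends to zero as $\tau\to\infty$.

The second column of $M=R\Pinf$ gives
\begin{equation}\label{mR}
m=\frac{R_{12}+R_{11}\gamma_a\Delta^{-2}}{R_{22}+R_{21}\gamma_a\Delta^{-2}},
\end{equation}
and $|\gamma_a\Delta^{-2}|\lesssim\tau^{-2}$ at $z=i\tau$ for large $\tau$. By \eqref{recover}, we conclude that $q(0,1)=2i(R_1)_{12}$. This proves \eqref{main}.

Now let $p\ge3$. Lemma \ref{lem:split}(c),(d) bounds $\jb s^{1/4}\varepsilon$ in both $L^1$ and $L^2$. By \eqref{J} and Lemma \ref{lem:R}, $\|\jb s^{1/4}J\|_{L^1}\lesssim1$. The right-hand side of \eqref{Rexp} is therefore $\lesssim\tau^{-1/4}+\rho^2/\tau$. Inserting this into \eqref{mR} gives \eqref{unif}.
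\end{proof}

\section{Weak-$*$ limits of the RH problem}\label{sec:weak}

Estimate \eqref{unif} reduces the convergence of $q(0,1)$ to that of the Weyl function at fixed $z$. We obtain the latter from Liouville's theorem.

\begin{proposition}\label{prop:weak}
Let $p\ge3$ be odd. Let $q_n$ be real Schwartz functions in an admissible set, and suppose that $q_n\to\mu$ weak-$*$. Then $\cU(q_n)$ converges.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:jost}, assumption \eqref{H} holds with $A,c,\rho$ independent of $n$. So $\cU(q_n)$ is bounded, by \eqref{main}. Suppose that it converges along two subsequences. We must show that the two limits agree. We pass to further subsequences freely, and we mark limits along the second one with a tilde.

\emph{Step 1: the data at time zero.} We may assume that $|q_n|\,dy$ converges weak-$*$ along both subsequences. Choose a point $y_*$ that is an atom of neither limit. Then $U_n(y)=\int_{y_*}^yq_n$ converges, boundedly and outside a countable set, to the primitive $U$ of $\mu$ based at $y_*$.

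The matrices $M_n^0(y_*,\cdot)$ are uniformly bounded in $\Omega$. By Montel's theorem we may assume that they converge to $M^0$ and $\widetilde M^0$. These limits are bounded in $\Omega$ and have determinant one. We claim that
\begin{equation}\label{D}
D:=(M^0)^{-1}\widetilde M^0\quad\text{is diagonal.}
\end{equation}

Fix $z\in\Omega$ and put $K=\left(\begin{smallmatrix}0&1\\ \sigma&0\end{smallmatrix}\right)$. Since $q_n$ is real, the substitution $Y=e^{U_nK}X$ turns the first equation of \eqref{lax} into
\[
X_y=-iz\,e^{-U_nK}\sigma_3e^{U_nK}X.
\]
The coefficient converges boundedly almost everywhere. So solutions whose values at $y_*$ converge tend, locally uniformly, to solutions of the same equation with $U$ in place of $U_n$. This limit equation is traceless, and it is the same for both subsequences.

The solutions $u_ne^{iyz}$ are $O(e^{-\eta y})$, uniformly in $n$. Their two limits therefore decay as $y\to+\infty$. The Wronskian of these limits is constant, and hence zero. So the second columns of $M^0$ and $\widetilde M^0$ are proportional. The same argument at $y=-\infty$ applies to the first columns. This proves \eqref{D}.

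\emph{Step 2: the transfer matrix.} Let $T_n$ be the transfer matrix from $(y_*,0)$ to $(0,1)$. In $\Omega$,
\[
T_n(z)=M_n(z)\,e^{-i(\omega(z)-y_*z)\sigma_3}M_n^0(y_*,z)^{-1}.
\]
By \eqref{Mbound} and the symmetry $T_n(\bar z)^\#=T_n(z)$, we have $|T_n(z)|\le C(z)(1+|\eta|^{-1/2})$ for $|z|>\rho$. Here $C(z)$ is locally bounded and independent of $n$. The sub-mean value inequality and the maximum principle show that the entire functions $T_n$ are locally uniformly bounded in $\C$.

We may thus assume that $T_n$ converges to entire functions $T$ and $\widetilde T$, and that $M_n$ converges in $\Omega$ to $M$ and $\widetilde M$. Since $D$ is diagonal,
\begin{equation}\label{TT}
T\widetilde T^{-1}=MD\widetilde M^{-1}\qquad\text{in }\Omega.
\end{equation}
By \eqref{Mbound} and symmetry, the entire function $T\widetilde T^{-1}$ is $O(1+|\eta|^{-1})$ for $|z|>\rho$. The sub-mean value inequality for $|T\widetilde T^{-1}|^{1/2}$ on discs of radius one shows that it is bounded. Hence it is a constant matrix $B$. Evaluating at $z=0$, we see that $B$ is real and lies in $\mathbb G$. So
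\[
B=\begin{pmatrix}b_1&\sigma b_2\\ b_2&b_1\end{pmatrix},\qquad b_1,b_2\in\R.
\]

\emph{Step 3: the Weyl function.} Write $m=M_{12}/M_{22}$ and $\widetilde m=\widetilde M_{12}/\widetilde M_{22}$. By \eqref{unif}, these are the finite limits of $m_n$ at $z=i\tau$, $\tau\ge\tau_0$, and both tend to zero as $\tau\to\infty$. By \eqref{TT} we have $B\widetilde M=MD$, so $B(\widetilde m,1)^T$ is proportional to $(m,1)^T$. Letting $\tau\to\infty$ gives $b_2=0$. Hence $B=\pm I$ and $m=\widetilde m$.

By \eqref{unif} once more, the two limits of $\cU(q_n)$ differ by at most $2C\tau^{-1/4}$ for every $\tau\ge\tau_0$. They are therefore equal.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proofs of Theorems \ref{th1} and \ref{th2}}
By Lemma \ref{lem:jost}, the datum $q_0$ satisfies \eqref{H}. In Theorem \ref{th1} we may take $\rho=0$, with $c$ depending only on $A$. In Theorem \ref{th2} the constants $A,c,\rho$ depend only on $\cK$.

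The Jost function of $q_0^{x,t}$ at $(y,z)$ equals that of $q_0$ at $(x+t^{1/p}y,\,t^{-1/p}z)$. So $q_0^{x,t}$ satisfies \eqref{H} with the same $A$ and $c$, and with $\rho$ replaced by $t^{1/p}\rho$. The constant in \eqref{main} does not depend on $\rho$. Hence \eqref{scale} gives
\[
|q(x,t)|\lesssim t^{-1/p}\big(\cN[q_0^{x,t}](0,1)+t^{1/p}\rho\big)=\cN[q_0](x,t)+\rho.
\]
This proves both theorems.\qed

\subsection{Proof of Theorem \ref{th3}}
Let $\cK$ be an admissible set of real measures. Let $j_k$ be a nonnegative smooth approximate identity with compact support, and let $0\le\chi\le1$ be a smooth cutoff equal to one near the origin. For $\mu\in\cK$, the functions
\begin{equation}\label{moll}
\mu_{(k)}=\chi(\cdot/k)\,(\mu*j_k)
\end{equation}
are real Schwartz functions and converge weak-$*$ to $\mu$. They all lie in one admissible set $\cK'$, which depends only on $\cK$. This shows that (a) and (b) determine $q[\mu]$.

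Define $\cU(\mu)=\lim_k\cU(\mu_{(k)})$. The limit exists by Proposition \ref{prop:weak}. The union of two admissible sets is admissible. By interlacing sequences, every admissible sequence of real Schwartz functions converging weak-$*$ to $\mu$ therefore gives the same limit.

Suppose that $\mu_n\to\mu$ weak-$*$ in $\cK$. The weak-$*$ topology is metrizable on bounded sets. So we can choose Schwartz functions $q_n\in\cK'$ with $q_n\to\mu$ and $|\cU(q_n)-\cU(\mu_n)|<1/n$. It follows that $\cU(\mu_n)\to\cU(\mu)$.

Now put
\begin{equation}\label{defq}
q[\mu](x,t)=t^{-1/p}\,\cU(\mu^{x,t}).
\end{equation}
Property (a) is \eqref{scale}. If also $(x_n,t_n)\to(x,t)$ with $t>0$, then the measures $\mu_n^{x_n,t_n}$ stay in an admissible set and converge weak-$*$ to $\mu^{x,t}$. Hence $q[\mu_n](x_n,t_n)\to q[\mu](x,t)$. This proves the continuity of $q[\mu]$ and property (b). Since $|\mu_{(k)}|\le|\mu|*j_k$, we have $\limsup_k\cN[\mu_{(k)}]\le\cN[\mu]$. So \eqref{est1} and \eqref{est2} pass to the limit.

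Finally, let $p=3$. By H\"older's inequality,
\[
\cN[\mu](x,t)^3\le|\mu|(\R)^2\,t^{-3/4}\int_\R|x-y|^{-3/4}\,d|\mu|(y).
\]
Thus for every $X>0$,
\begin{equation}\label{L3}
\int_0^s\int_{-X}^X|q[\mu]|^3\,dx\,dt\le C_Xs^{1/4},\qquad0<s\le1,
\end{equation}
uniformly for $\mu$ in an admissible set. For $\phi\in C_c^\infty(\R)$ and $s>0$, the Schwartz solutions $q=q[\mu_{(k)}]$ satisfy
\[
\int q(x,s)\phi\,dx-\int\phi\,d\mu_{(k)}=\int_0^s\!\!\int\big(q\phi'''-2\sigma q^3\phi'\big)\,dx\,dt.
\]
We let $k\to\infty$, using (b) away from $t=0$ and \eqref{L3} near $t=0$. The same identity then holds for $q[\mu]$ and $\mu$. It shows that $q[\mu]$ solves \eqref{mkdv} in the sense of distributions, and that $q[\mu](s)\to\mu$ as $s\downarrow0$.\qed

\subsection{Proof of Corollary \ref{cor}}
By \eqref{defq},
\[
t^{1/p}q[\mu](x_0+t^{1/p}X,t)=q[\mu^{x_0,t}](X,1).
\]
For $t\le1$ the measures $\mu^{x_0,t}$ form an admissible set. Indeed, stretching preserves the total variation and does not increase the $W^{1,1}$ norm of a density. As $t\downarrow0$ they converge weak-$*$ to $\mu(\{x_0\})\delta_0$. Part (a) follows from Theorem \ref{th3}(b).

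Under the assumption of part (b), the measures $\mu^{0,t}$ with $t\ge1$ form an admissible set. They converge to $\mu(\R)\delta_0$ as $t\to\infty$, which gives locally uniform convergence. The measures $|\mu^{0,t}|$ are tight and $\kappa>0$. So \eqref{est1} shows that $q[\mu^{0,t}](X,1)\to0$ as $|X|\to\infty$, uniformly in $t\ge1$, and the same holds for $Q_{\mu(\R)}$. The convergence is therefore uniform.\qed

\appendix
\section{The scalar model problem}

Recall that $\varphi_y(z)=2^{p-1}z^p-yz$ and $E_y^\pm=e^{\pm2i\varphi_y}\mathbf 1_{\{\pm\varphi_y'>0\}}$. In this appendix the constants depend only on $p$.

\begin{lemma}\label{lem:model}
For each $y\in\R$ we have $E_y^\pm=H_y^\pm+h_y^\pm$ on $\R$, where the two terms are measurable in all variables and have the following properties.
\begin{enumerate}[label=\emph{(\alph*)}]
\item $H_y^\pm$ is analytic in $\C_+$ and continuous up to $\R$, with $|H_y^\pm|\lesssim1$.
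\item $|H_y^\pm(i\tau)|\lesssim\tau^{-2}$ for $\tau\ge2$.
\item $\|h_y^\pm\|_{L^\infty}\lesssim1$ and $\|h_y^\pm\|_{L^1}\lesssim\jb y^{-\kappa}$.
\item If $p\ge3$, then $\|\jb\xi^{1/2}h_y^\pm\|_{L^1}\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi=\pm\varphi_y$, and put
\[
\lambda=\jb y^{1/(p-1)},\qquad\ell(\xi)=\jb\xi^{1-p/2},\qquad s(\xi)=\ell(\xi)\varphi'(\xi).
\]
Thus $\lambda^{1-p/2}=\jb y^{-\kappa}$. We first show that, for $0\le\nu\le1/2$,
\begin{equation}\label{sest}
\int_\R\jb\xi^\nu e^{-|s|}\,d\xi\lesssim\lambda^{\nu+1-p/2},\qquad\sup_\xi\,\ell^{-1}e^{-|s|}\lesssim\lambda^{p/2-1}.
\end{equation}
Fix a large constant $k$. For $|\xi|\ge k\lambda$ we have $|s|\gtrsim|\xi|^{p/2}$, so this region obeys both bounds. For $|\xi|\le k\lambda$ the second bound is trivial, and so is the first if $\lambda$ is bounded. Now let $\lambda$ be large. For $|\xi|\le\lambda/k$ we have $|s|\gtrsim\lambda^{p/2}$, so this region is negligible. On each of the two remaining intervals, $\varphi'$ is monotone, $|\varphi''|\asymp\lambda^{p-2}$ and $\ell\asymp\lambda^{1-p/2}$. Taking $\varphi'$ as the variable of integration gives \eqref{sest}.

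For $j\ge2$ we have $|\varphi^{(j)}|\ell^j\lesssim1$. By Taylor's formula,
\[
|e^{2i\varphi(\xi+i\eta)}|\lesssim e^{-2\eta\varphi'(\xi)},\qquad0\le\eta\le\ell(\xi).
\]
Choose a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. In the closed upper half-plane put
\[
G(z)=e^{2i\varphi(z)}\chi(s(\xi))\big(1-\chi(\eta/\ell(\xi))\big),\qquad F=\bar\partial G.
\]
Then $|G|\lesssim1$. On the support of $\chi'(s)$ we have $s\le1$ and $|s'|\lesssim1/\ell$. On the support of $\chi(s)\chi'(\eta/\ell)$ we have $|e^{2i\varphi}|\lesssim e^{-s}$ and $|\nabla(\eta/\ell)|\lesssim1/\ell$. Hence
\begin{equation}\label{F}
|F(z)|\lesssim\ell(\xi)^{-1}e^{-|s(\xi)|}\mathbf 1_{\{\eta\le\ell(\xi)\}}.
\end{equation}
By \eqref{sest}, $\|F\|_{L^1}\lesssim\lambda^{1-p/2}$ and $\|F\|_{L^\infty}\lesssim\lambda^{p/2-1}$.

With $dA$ denoting area measure, define
\[
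\Phi(z)=\frac1\pi\iint_{\C_+}F(\zeta)\Big(\frac1{z-\zeta}-\frac1{z-\bar\zeta}\Big)\,dA(\zeta),\qquad H_y^\pm=G-\Phi.
\]
The function $\Phi$ is continuous, $\bar\partial\Phi=F$ in $\C_+$, and $|\Phi|\lesssim(\|F\|_{L^1}\|F\|_{L^\infty})^{1/2}\lesssim1$. This proves (a). The kernel in the definition of $\Phi$ has modulus
\[
\frac{2\im\zeta}{|z-\zeta||z-\bar\zeta|},
\]
and both $F$ and $G$ vanish above the line $\im z=1$. This proves (b).

On the real line,
\[
h_y^\pm=e^{2i\varphi}\big(\mathbf 1_{\{s>0\}}-\chi(s)\big)+\Phi.
\]
This function is bounded, and its first term is $O(e^{-|s|})$. For real $z$ the kernel of $\Phi$ is a multiple of the Poisson kernel. For $0<\im\zeta\le1$ and $0\le\nu\le1/2$,
\[
\int_\R\jb\xi^\nu\frac{\im\zeta}{|\xi-\zeta|^2}\,d\xi\lesssim\jb{\re\zeta}^\nu.
\]
Together with \eqref{F} and \eqref{sest}, this gives $\|\jb\xi^\nu h_y^\pm\|_{L^1}\lesssim\lambda^{\nu+1-p/2}$. The choices $\nu=0$ and $\nu=1/2$ prove (c) and (d).
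\end{proof}

\end{document}
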